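\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.7cm,right=2.7cm,top=3cm,bottom=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\parindent 0pc
\parskip 6pt

\title[Optimal regularity of stable solutions]{Optimal regularity via a Poincar\'e type formula for stable solutions of quasilinear anisotropic elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the dimensions in which stable solutions of $-\dv(\nabla G(\nabla u))=f(u)$ satisfy an interior bound independent of $f$, for all convex integrands $G$ with $p$-growth. A H\"older estimate holds if $N\le p+2$. Boundedness fails if $N>p+2$, and the optimal Lebesgue exponent is then $Np/(N-p-2)$. For uniformly convex $G$ the last regular dimension is thus $4$, against $9$ for the Laplacian. We also give counterexamples in $\R^6$ with $f$ positive, and in $\R^9$ with $f$ positive, increasing and convex. For the Laplacian, the method yields the optimal integrability of the gradient when $f\ge0$ and $N\ge26$.
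\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^N$ be open, $N\ge2$, and let $u\in C^1(\Omega)$ solve
\begin{equation}\label{eq}
-\dv\big(\nabla G(\nabla u)\big)=f(u)\quad\text{in }\Omega
\end{equation}
in the weak sense, that is,
\[
\int_\Omega\langle\nabla G(\nabla u),\nabla\varphi\rangle=\int_\Omega f(u)\varphi,\qquad\varphi\in C^1_c(\Omega).
\]
Throughout, $f\in C^1(\R)$, and $G$ is subject to
\begin{itemize}
\item[$(h_G)$]
\begin{enumerate}
\item[(i)] $G\in C^1(\R^N)\cap C^3(\R^N\setminus\{0\})$;
\item[(ii)] for some $p>1$, $\kappa\in[0,1]$ and $0<\lambda\le\Lambda$, the matrix $A:=D^2G$ satisfies
\[
\lambda(\kappa+|\xi|)^{p-2}|h|^2\le\langle A(\xi)h,h\rangle\le\Lambda(\kappa+|\xi|)^{p-2}|h|^2,\quad\xi\neq0,\ h\in\R^N.
\]
\end{enumerate}
\end{itemize}
This class contains the integrands $B(H(\xi))$ of \cite{CFV,SV}, where $H$ is a uniformly elliptic Finsler norm, and in particular the Finsler $p$-Laplacian. For $p=2$ it contains the smooth uniformly convex integrands of Hilbert's nineteenth problem.

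We write $Z_u:=\{\nabla u=0\}$.

\begin{defn}
A weak solution $u\in C^1(\Omega)$ of \eqref{eq} is stable if
\begin{equation}\label{stab}
\int_\Omega\langle A(\nabla u)\nabla\varphi,\nabla\varphi\rangle-f'(u)\varphi^2\ge0
\end{equation}
for all $\varphi\in C^1_c(\Omega\setminus Z_u)$.
\end{defn}

\begin{rem}
Our estimates need only these test functions. In our counterexamples $G$ is smooth and \eqref{stab} holds for all $\varphi\in C^1_c(\Omega)$.
\end{rem}

Brezis \cite{B} asked whether dimension $10$ is the threshold for the regularity of stable solutions of $-\Delta u=f(u)$. Cabr\'e, Figalli, Ros-Oton and Serra \cite{CFRS} showed that it is, by proving a H\"older estimate independent of $f\ge0$ for $N\le9$. The sign condition was recently removed by Huang, Zhou and Zou \cite{HZZ}. Here we find the threshold for the class $(h_G)$ with arbitrary $f$. We set
\[
q_*:=\frac{Np}{N-p-2}\qquad\text{if }N>p+2,
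\]
and begin with the positive result.

\begin{thm}\label{T1}
Assume $(h_G)$. Let $u\in C^1(B_1)$ be a stable solution of \eqref{eq} and let $E:=\|\kappa+|\nabla u|\|_{L^p(B_1)}$.
\begin{enumerate}
\item[(i)] If $N\le p+2$, then $[u]_{C^{0,\alpha}(B_{1/2})}\le CE$.
\item[(ii)] If $N>p+2$, then $\|u-\bar u\|_{L^q(B_{1/2})}\le CE$ for some $q>q_*$, where $\bar u$ is the mean of $u$ in $B_{1/2}$.
\end{enumerate}
The constants $\alpha>0$, $q$ and $C$ depend only on $N$, $p$ and $\Lambda/\lambda$.
\end{thm}

The starting point is the geometric Poincar\'e formula of Sternberg and Zumbrun \cite{SZ}. It was carried over to quasilinear operators in \cite{FSV}, and to anisotropic ones by Sciunzi and Vuono \cite{SV}, in order to prove one-dimensional symmetry. We test it with powers of Riesz potentials, and deduce how much energy a union of small cubes can carry.

Both the dimension and the exponent in Theorem \ref{T1} are optimal, already for smooth isotropic integrands.

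\begin{thm}\label{T2}
Let $N>p+2$ and $q_*<q<\infty$. There exist a smooth integrand $G(\xi)=B(|\xi|)$ satisfying $(h_G)$, functions $f_j\in C^\infty(\R)$, and radial stable solutions $u_j\in C^\infty(\overline B_1)$ of $-\dv(\nabla G(\nabla u_j))=f_j(u_j)$, vanishing on $\partial B_1$, such that
\[
\sup_j\|\nabla u_j\|_{L^p(B_1)}<\infty,\qquad\|u_j\|_{L^q(B_{1/2})}\to\infty.
\]
\end{thm}

The hypotheses on $f$ used in \cite{CFRS} do not restore dimension $9$.

\begin{thm}\label{T3}
Let $p=2$. In each of the following cases there is a smooth integrand $G(\xi)=B(|\xi|)$ satisfying $(h_G)$ with the stated property.
\begin{enumerate}
\item[(i)] $N=6$. There are positive $f_j\in C^\infty(\R)$ and corresponding stable solutions $u_j\in C^\infty(\overline B_1)$, bounded in $W^{1,2}_0(B_1)$, with $u_j(0)\to\infty$.
\item[(ii)] $N=9$. There is a positive, increasing, convex and superlinear $f\in C^\infty(\R)$ for which \eqref{eq} has an unbounded weak solution $u\in W^{1,2}_0(B_1)$, with $f(u),f'(u)\in L^1(B_1)$, satisfying \eqref{stab} for all $\varphi\in C^1_c(B_1)$.
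\end{enumerate}
\end{thm}

For the Laplacian, every solution as in (ii) is bounded when $N\le9$, see \cite{CFRS}.

Keeping track of the constants in the proof of Theorem \ref{T1} also gives a sharp result for the Laplacian itself.

\begin{thm}\label{T4}
Let $N\ge26$ and $f\ge0$. Every stable solution $u\in C^2(B_1)$ of $-\Delta u=f(u)$ satisfies
\[
\|\nabla u\|_{L^{s_N,\infty}(B_{1/2})}\le C(N)\|\nabla u\|_{L^2(B_1)},\qquad s_N:=\frac{2N}{N-2-2\sqrt{N-1}}.
\]
\end{thm}

Here $L^{s_N,\infty}$ is the weak Lebesgue space. It cannot be replaced by $L^{s_N}$, because the extremal solution $|x|^{2+\sqrt{N-1}-N/2}-1$ of \cite{BV} is a limit of classical stable solutions. The exponent $s_N$ was known for radial solutions \cite{CC,V}. Without symmetry, the best exponent we know of is $2+4/(N-2-2\sqrt{N-1})$, from \cite{HZZ}, where the optimal Lebesgue exponents for $u$ itself are also announced.

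\begin{rem}
Theorems \ref{T1} and \ref{T2} give a complete answer for the class $(h_G)$ with arbitrary $f$, but not for its subclasses. For $p=2$, we do not decide $N=5$ when $f\ge0$, nor $5\le N\le8$ when $f$ is also increasing and convex. Our counterexamples are not homogeneous in $\xi$, so they do not apply to the Finsler $p$-Laplacian. Theorem \ref{T4} leaves $N\le25$ open.
\end{rem}

The Poincar\'e formula was first applied to regularity by Cabr\'e \cite{C10}, who reached $N\le4$ for the Laplacian. His second proof \cite{C19} combines it with a Hardy inequality on the level sets, and Section \ref{S3} follows that idea. The exponent $q_*$ and the range $N\le p+2$ appear in \cite{CS} for the Laplacian and in \cite{CaS} for the $p$-Laplacian. For these two operators larger ranges were later obtained with the test function $x\cdot\nabla u$, see \cite{CFRS,CMS}, the survey \cite{C26}, and \cite{Luo} for variable coefficients. Theorem \ref{T2} shows that no such improvement is possible under $(h_G)$ alone. For anisotropic operators, the results we know of concern particular nonlinearities, see \cite{HL} and its references.

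In the counterexamples we prescribe the solution and read off the equation from it. This device is familiar for radial stable solutions \cite{V} and for vectorial minimizers \cite{MS}. What we add is the choice of a slope $|\nabla u|$ that is almost a step function, together with a $B''$ that is very large on its steps.

\section{Notation and preliminary results}

Let $u$ be a $C^1$ weak solution. In $\Omega\setminus Z_u$ the equation is locally uniformly elliptic. By standard theory \cite{GT}, $u\in C^2(\Omega\setminus Z_u)$, and $u_i:=\partial_iu$ satisfies
\begin{equation}\label{lin}
\int\langle A(\nabla u)\nabla u_i,\nabla\varphi\rangle=\int f'(u)u_i\varphi
\end{equation}
for Lipschitz $\varphi$ with compact support in $\Omega\setminus Z_u$. By approximation, \eqref{stab} also holds for such $\varphi$.

We put $w:=|\nabla u|$ and $\omega:=(\kappa+w)^{p-2}w^2$, with $\omega=0$ on $Z_u$. Then
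\begin{equation}\label{omega}
\omega\le(\kappa+w)^p,\qquad w^p\le C(p)(\omega+\kappa^p).
\end{equation}
Outside $Z_u$ we define
\[
\nu:=\frac{\nabla u}{w},\qquad\Pi:=I-\nu\otimes\nu,\qquad R_{jk}:=\partial_j\nu_k,\qquad\tau:=\partial_\nu\nu=\frac{\Pi\nabla w}{w}.
\]
Thus $|R|^2=\sum_ik_i^2+|\tau|^2$, where $k_i$ are the principal curvatures of the level set. Integrals involving these quantities are taken over $\Omega\setminus Z_u$. A colon denotes the scalar product of matrices.

We write $Q_0:=[-\frac12,\frac12)^N$ and $\Omega_0:=B_{3\sqrt N}$, and fix $\chi\in C^\infty_c(\Omega_0)$ with $\chi=1$ in $B_{2\sqrt N}$. Dyadic cubes are obtained by repeated bisection of $Q_0$. The cube $2Q$ has the centre of $Q$ and twice its side. An \emph{$(n,\ell)$-set} is a union of $n$ distinct dyadic cubes of side $\ell$.

\begin{lem}\label{emb}
Let $0<\theta<(\alpha+1)/N<1$ and $g\in W^{1,1}(Q_0)$. If $\int_S|\nabla g|\le n^\theta\ell^\alpha$ for every $(n,\ell)$-set $S$, then
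\[
\Big\|g-\int_{Q_0}g\Big\|_{L^{N/(N-1-\alpha),\infty}(Q_0)}\le C(N,\theta,\alpha).
\]
\end{lem}

\begin{proof}
Let $\beta:=N-1-\alpha>0$. Since $\beta<N(1-\theta)$, we can fix $\varepsilon>0$ with $\beta+\varepsilon<N(1-\theta)$. Let $g_j$ be the function equal to the mean of $g$ on each dyadic cube $Q$ of side $2^{-j}$, and let $d_Q:=2^{j(N-1)}\int_Q|\nabla g|$. By Poincar\'e's inequality, $|g_{j+1}-g_j|\le Cd_Q$ in $Q$. By hypothesis $d_Q\le2^{j\beta}$, and at most $(2^{j\beta}/s)^{1/(1-\theta)}$ cubes of side $2^{-j}$ have $d_Q>s$.

Given an integer $J\ge0$, remove from $Q_0$ all cubes of side $2^{-j}$, $j\ge J$, with $d_Q>2^{J\beta-\varepsilon(j-J)}$. Summing over $j$, we find $|g-g_0|\le C2^{J\beta}$ almost everywhere in what is left. The removed set has measure at most
\[
\sum_{j\ge J}2^{-jN}2^{(j-J)(\beta+\varepsilon)/(1-\theta)}\le C2^{-JN}.
\]
As $J$ is arbitrary, this is the claim.
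\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S3}

In this section $u$ is a stable solution in $\Omega_0$ with $\nabla u$ bounded, and $K:=\Lambda/\lambda$. The first lemma is the Poincar\'e formula of \cite{SZ,FSV,SV}, in the form we need.

\begin{lem}\label{poinc}
For every $\eta\in C^1_c(\Omega_0)$,
\begin{equation}\label{P}
\int\omega|R|^2\eta^2\le K\int\omega|\nabla\eta|^2.
\end{equation}
\end{lem}

\begin{proof}
Let $w_\varepsilon:=(w-\varepsilon)^+$ and $A=A(\nabla u)$. Take $\varphi=\nu_iw_\varepsilon\eta^2$ in \eqref{lin} and sum over $i$. Since $\nabla u_i=\nu_i\nabla w+w\nabla\nu_i$ and $\sum_i\nu_i\nabla\nu_i=0$, we get
\[
\int f'(u)ww_\varepsilon\eta^2=\int\langle A\nabla w,\nabla(w_\varepsilon\eta^2)\rangle+ww_\varepsilon\eta^2\sum_i\langle A\nabla\nu_i,\nabla\nu_i\rangle.
\]
The choice $\varphi=w_\varepsilon\eta$ in \eqref{stab} gives
\[
\int f'(u)w_\varepsilon^2\eta^2\le\int\langle A\nabla w,\nabla(w_\varepsilon\eta^2)\rangle+w_\varepsilon^2\langle A\nabla\eta,\nabla\eta\rangle.
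\]
Subtracting, and using $ww_\varepsilon-w_\varepsilon^2=\varepsilon w_\varepsilon$,
\[
\int ww_\varepsilon\eta^2\sum_i\langle A\nabla\nu_i,\nabla\nu_i\rangle\le\int w_\varepsilon^2\langle A\nabla\eta,\nabla\eta\rangle+\varepsilon\int f'(u)w_\varepsilon\eta^2.
\]
We conclude by $(h_G)$ and monotone convergence.
\end{proof}

Let $\vartheta:=1+(p-2)w/(\kappa+w)$, so that $0<\vartheta\le\max\{1,p-1\}$. For $h\in\R^N$ let $R_h$ be the matrix with entries $\langle h,\nu\rangle\Pi_{jk}-\vartheta\nu_j(\Pi h)_k$. Then
\[
R:R_h=\langle h,\nu\rangle\tr R-\vartheta\langle\tau,h\rangle,\qquad|R_h|^2=(N-1)\langle h,\nu\rangle^2+\vartheta^2|\Pi h|^2.
\]

\begin{lem}
For every $Y\in C^1_c(\Omega_0;\R^N)$,
\begin{equation}\label{var}
\int\omega\,\Pi:DY=\int\omega\,R:R_Y.
\end{equation}
Consequently, for $\eta\in C^1_c(\Omega_0)$ and $h\in C^1(\Omega_0;\R^N)$,
\begin{equation}\label{H}
\int\omega\Big[2\,\Pi:D(\eta^2h)-\eta^2|R_h|^2-K|\nabla\eta|^2\Big]\le0.
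\end{equation}
\end{lem}

\begin{proof}
For a $C^1$ function $\psi=\psi(w)$ we have, outside $Z_u$,
\[
\dv(\psi\,\Pi Y)=\psi\big(\Pi:DY-\langle Y,\nu\rangle\tr R\big)+(w\psi'-\psi)\langle\tau,Y\rangle.
\]
Take $\psi=(\kappa+w)^{p-2}w_\varepsilon^2$, for which the left side has integral zero. As $\varepsilon\to0$, we have $\psi\to\omega$ and $w\psi'-\psi\to\vartheta\omega$, and both functions are bounded by $C\omega$. Since $\omega|R|\in L^1_{loc}$ by \eqref{P}, dominated convergence gives \eqref{var}. For \eqref{H}, take $Y=\eta^2h$ and use $2R:R_h\le|R|^2+|R_h|^2$ and \eqref{P}.
\end{proof}

We shall apply \eqref{H} with parameters $2<a<M<N-1$, in two situations.
\begin{itemize}
\item[(a)] $N\ge4$, $M=N-\frac43$, and $a$ is close enough to $2$, in terms of $N$, $p$ and $K$.
\item[(b)] $G(\xi)=|\xi|^2/2$, $\kappa=0$, $N\ge26$, and $a=2+2\sqrt{N-1}$.
\end{itemize}
Situation (b) is needed only for Theorem \ref{T4}. We put
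\[
m:=M-2,\qquad\sigma:=\frac{a-2}{m}\in(0,1),\qquad\text{so that}\quad m(1-\sigma)=M-a.
\]
Let $\mu\neq0$ be a positive measure on $Q_0$ with bounded density. Since $m+2<N$, the potential
\[
U(x):=\int|x-y|^{-m}d\mu(y)
\]
is of class $C^2$. For fixed $x$, let $\E$ be the mean in $y$ with respect to the probability measure $|x-y|^{-m}d\mu(y)/U(x)$, and set
\[
\zeta:=\frac{x-y}{|x-y|^2},\qquad v:=\E\zeta,\qquad V:=\E|\zeta-v|^2=\E|\zeta|^2-|v|^2.
\]

\begin{lem}\label{pot}
In situations {\rm(a)} and {\rm(b)},
\[
\int_{B_{2\sqrt N}}\omega\,U^\sigma V\le C\mu(Q_0)^\sigma\int_{\Omega_0}\omega,
\]
where $C$ depends only on $N$, $p$, $K$, $a$ and $M$.
\end{lem}

\begin{proof}
Differentiating under the integral sign, we find $\nabla U=-mUv$ and
\[
D(U^\sigma v)=U^\sigma\Big(\E\big[|\zeta|^2I-M\zeta\otimes\zeta\big]+(M-a)\,v\otimes v\Big).
\]
Take $\eta=\chi U^{\sigma/2}$ and $h=tv$ in \eqref{H}, with $t>0$. On the support of $\nabla\chi$ we have $U\le C\mu(Q_0)$ and $|v|\le C$. Hence
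\[
\int\omega\chi^2U^\sigma\Phi\le C\mu(Q_0)^\sigma\int_{\Omega_0}\omega,
\]
where
\begin{align*}
\Phi:={}&2t\Big[(N-1)\E|\zeta|^2-M\,\E|\Pi\zeta|^2+(M-a)|\Pi v|^2\Big]\\
&-t^2\Big[(N-1)\langle v,\nu\rangle^2+\vartheta^2|\Pi v|^2\Big]-\frac K4(a-2)^2|v|^2.
\end{align*}
It remains to choose $t$ so that $\Phi\ge cV$ with $c>0$.

In situation (a), let $c_1:=\max\{N-1,(p-1)^2\}$ and $t:=1/(3c_1)$. Since $N-1-M=\frac13$ and $|v|^2\le\E|\zeta|^2$,
\[
\Phi\ge\Big(\frac{2t}3-c_1t^2-\frac K4(a-2)^2\Big)\E|\zeta|^2\ge\frac t6V,
\]
provided $K(a-2)^2\le2t/3$.

In situation (b) we have $K=\vartheta=1$ and $(a-2)^2/4=N-1$. Take $t=1$. From $\E|\zeta|^2=|v|^2+V$, $\E|\Pi\zeta|^2\le|\Pi v|^2+V$ and $\langle v,\nu\rangle^2=|v|^2-|\Pi v|^2$ we obtain
\[
\Phi\ge2(N-1-M)V+(N-2-2a)|\Pi v|^2.
\]
The last coefficient equals $(\sqrt{N-1}-5)(\sqrt{N-1}+1)$, which is nonnegative for $N\ge26$.
\end{proof}

The next result is the main estimate of the section.

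\begin{thm}\label{cubes}
In situations {\rm(a)} and {\rm(b)}, let $m<D\le M$. Every $(n,\ell)$-set $S$ is covered by finitely many dyadic cubes $Q_i$, of sides $\ell_i$, such that
\begin{equation}\label{cover}
\sum_i\ell_i^{D-M}\int_{2Q_i}\omega\le C\,(n\ell^D)^{1-\frac{M-a}{D}}\int_{\Omega_0}\omega.
\end{equation}
In particular, taking $D=M$,
\begin{equation}\label{energy}
\int_S\omega\le Cn^{a/M}\ell^a\int_{\Omega_0}\omega.
\end{equation}
The constant depends only on $N$, $p$, $K$, $a$, $M$ and $D$.
\end{thm}

\begin{proof}
Among the coverings of $S$ by disjoint dyadic cubes of side at least $\ell$, choose one that minimizes $T:=\sum_i\ell_i^D$. Then $T\le n\ell^D$. Let $\mu$ have density $\sum_i\ell_i^{D-N}\mathbf 1_{Q_i}$, so that $\mu(Q_0)=T$.

Every dyadic cube $Q$ of side $s$ has $\mu(Q)\le s^D$. If $Q$ lies in some $Q_i$, this holds because $D\le N$. Otherwise it follows from minimality, since the cubes $Q_i\subset Q$ could be replaced by $Q$. Therefore $\mu(B_r(x))\le C\min\{r^D,T\}$ for all $x$ and $r$, and
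\[
U(x)=m\int_0^\infty\mu(B_r(x))\,r^{-m-1}dr\le CT^{1-m/D}.
\]
For $x\in2Q_i$ we have
\[
\min_{e\in\R^N}\int_{Q_i}|\zeta-e|^2|x-y|^{-m}dy\ge c\,\ell_i^{N-M}.
\]
Indeed, by scaling we may take $\ell_i=1$. Then $|x-y|^{-m}\ge c$, and the variance of $\zeta$ over $Q_i$ is a positive continuous function of $x$. It follows that
\[
UV=\int|\zeta-v|^2|x-y|^{-m}d\mu\ge c\sum_i\ell_i^{D-M}\mathbf 1_{2Q_i}.
\]
Writing $U^\sigma V=U^{\sigma-1}UV$ in Lemma \ref{pot}, we bound the left side of \eqref{cover} by
\[
CT^{(1-m/D)(1-\sigma)+\sigma}\int_{\Omega_0}\omega=CT^{1-\frac{M-a}D}\int_{\Omega_0}\omega.
\]
The exponent is positive because $D>m>M-a$, so $T$ may be replaced by $n\ell^D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
The function $u(x_0+rx)/r$ is a stable solution of an equation of the form \eqref{eq} with the same $G$. By a covering argument and Poincar\'e's inequality, we may therefore assume that $u$ is as in this section, put $E^p:=\int_{\Omega_0}(\kappa+w)^p$, and prove the estimates in a fixed neighbourhood of the origin.

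Let $N\ge4$, and take the parameters of situation (a). An $(n,\ell)$-set has measure $n\ell^N\le1$, so that $n\ell^N\le(n\ell^M)^{a/M}$. Then \eqref{omega} and \eqref{energy} give
\begin{equation}\label{wp}
\int_Sw^p\le CE^pn^{a/M}\ell^a.
\end{equation}
If $N\le p+2$, then $a>N-p$. The case $n=1$ of \eqref{wp} and Morrey's lemma \cite[Theorem 7.19]{GT} give (i), with $\alpha=1-(N-a)/p$.

If $N>p+2$, note that $M\ge2N/3>2N/(p+2)$. We may thus take $a$ so close to $2$ that $M>Na/(a+p)$ and $a<N-p$. By \eqref{wp} and H\"older's inequality,
\[
\int_Sw\le CE\,n^\theta\ell^{\alpha'},\qquad\theta:=1-\frac{1-a/M}{p},\quad\alpha':=N-\frac{N-a}{p}.
\]
The two conditions on $a$ say that $\theta<(\alpha'+1)/N<1$. Lemma \ref{emb} bounds $u$, minus its mean, in weak $L^{Np/(N-p-a)}$. This exponent exceeds $q_*$, and (ii) follows.

Finally, let $N\in\{2,3\}$ and fix $a>0$ with $N-p<a<N-1$. For $y\in Q_0$ put $\varrho:=(|x-y|^2+\varepsilon^2)^{1/2}$, and take $Y=\chi^2\varrho^{-a}(x-y)$ in \eqref{var}. We get
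\[
(N-1-a)\int\omega\chi^2\varrho^{-a}\le C\int\omega\chi^2|R|\varrho^{1-a}+C\int_{\Omega_0}\omega.
\]
Since $a<2$, Young's inequality and \eqref{P} give $\int\omega\chi^2\varrho^{-a}\le CE^p$. Letting $\varepsilon\to0$ and using \eqref{omega}, we find $\int_{B_r(y)}w^p\le CE^pr^a$ for $r\le1$. Morrey's lemma applies again.
\end{proof}

\section{Preliminaries for the proofs of Theorems \ref{T2} and \ref{T3}}

We first build singular radial solutions and give a criterion for their stability. We then approximate them by smooth stable solutions, and compute the criterion when the slope is close to a step function.

\subsection{Radial solutions}
Let $B\in C^\infty(\R)$ be even with $B''>0$, and let $G(\xi)=B(|\xi|)$. Given a smooth positive function $w$ of $r=|x|\in(0,1]$, put $b:=B'(w)$ and define $u$ and $f$ by
\begin{equation}\label{rad}
u(r):=\int_r^1w,\qquad f(u(r)):=r^{1-N}(r^{N-1}b)'=b'+\frac{N-1}{r}\,b.
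\end{equation}
As $u$ is strictly decreasing, $f$ is well defined and smooth on the range of $u$, and $u$ solves \eqref{eq} in $B_1\setminus\{0\}$.

Since $\langle A(\nabla u)\nabla\varphi,\nabla\varphi\rangle\ge B''(w)(\partial_r\varphi)^2$, it is enough to check stability along each ray. For $\varphi\in C^1([0,1])$ with $\varphi(1)=0$, let
\[
\mathcal Q_s(\varphi):=\int_s^1\big(B''(w)\varphi'^2-f'(u)\varphi^2\big)r^{N-1}dr.
\]
Differentiating \eqref{rad} and using $b'=B''(w)w'$, we obtain
\[
r^{1-N}\big(r^{N-1}B''(w)w'\big)'+f'(u)w=\frac{N-1}{r^2}\,b.
\]
Write $\varphi=w\eta$. Then $\varphi'^2=w^2\eta'^2+w'(w\eta^2)'$, and an integration by parts gives, for $s>0$,
\begin{equation}\label{Q}
\mathcal Q_s(\varphi)=\int_s^1\Big(B''(w)w^2\eta'^2-\frac{N-1}{r^2}\,bw\eta^2\Big)r^{N-1}dr-s^{N-1}b'(s)w(s)\eta(s)^2.
\end{equation}

Now fix $\gamma\ge1$ such that
\[
d:=N-2-p\gamma>0.
\]
A pair $(b,w)$ of smooth positive functions on $(0,\infty)$ is called \emph{admissible} if
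\[
b'<0,\quad w'<0,\quad b(r/2)=2^{(p-1)\gamma}b(r),\quad w(r/2)=2^\gamma w(r),\quad w(1/2)=1.
\]
Such a pair determines an integrand. Define $B'$ on $[w(1),\infty)$ by $B'(w(r))=b(r)$. Then $B''(w(r))=b'(r)/w'(r)>0$ and $B''(2^\gamma t)=2^{(p-2)\gamma}B''(t)$. Extend $B'$ to a smooth odd function on $\R$ with positive derivative. Both $B''(t)$ and $B'(t)/t$ are comparable to $(1+t)^{p-2}$ for $t>0$, so $G(\xi)=B(|\xi|)$ is smooth and satisfies $(h_G)$.

Let $u$ and $f$ be given by \eqref{rad}, which we now use for all $r>0$. Since $w$ is comparable to $r^{-\gamma}$ and $\gamma\ge1$, the function $u$ is unbounded. The inequality $d>0$ implies that $u\in W^{1,p}_0(B_1)$, that $f(u),f'(u)\in L^1(B_1)$, and that $r^{N-1}b\to0$ as $r\to0$. Hence $u$ is a weak solution in all of $B_1$. Set
\[
\mathsf m:=(N-1)\int_{1/2}^1bw\,r^{N-3}dr,\qquad\mathsf r:=\int_{1/2}^1\frac{dr}{B''(w)w^2r^{N-1}}=\int_{1/2}^1\frac{|w'|\,dr}{|b'|\,w^2r^{N-1}}.
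\]

\begin{lem}\label{hardy}
Let $(b,w)$ be admissible, and suppose that
\begin{equation}\label{crit}
\mathsf m\,\mathsf r\le(1-2^{-d/2})^2.
\end{equation}
Then, for $0<s<1$ and $\eta\in C^1([s,1])$ with $\eta(1)=0$,
\begin{equation}\label{hardy2}
\int_s^1\Big(B''(w)w^2\eta'^2-\frac{N-1}{r^2}\,bw\eta^2\Big)r^{N-1}dr\ge\frac{N-1}{N-2}\,s^{N-2}b(s)w(s)\eta(s)^2.
\end{equation}
In particular, $u$ satisfies \eqref{stab} for all $\varphi\in C^1_c(B_1)$.
\end{lem}

\begin{proof}
Extend $\eta$ by the constant $\eta(s)$ to $(0,s)$. For $k\ge0$ let $I_k:=[2^{-k-1},2^{-k}]$ and $e_k:=\int_{I_k}B''(w)w^2\eta'^2r^{N-1}dr$. By scaling, the integrals that define $\mathsf m$ and $\mathsf r$, when taken over $I_k$, equal $2^{-kd}\mathsf m$ and $2^{kd}\mathsf r$. The Cauchy--Schwarz inequality gives
\[
(2^{-kd}\mathsf m)^{1/2}\max_{I_k}|\eta|\le(\mathsf m\,\mathsf r)^{1/2}\sum_{j=0}^k2^{-(k-j)d/2}e_j^{1/2}.
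\]
By Young's inequality for convolutions and \eqref{crit},
\[
(N-1)\int_0^1bw\eta^2r^{N-3}dr\le\frac{\mathsf m\,\mathsf r}{(1-2^{-d/2})^2}\sum_ke_k\le\int_s^1B''(w)w^2\eta'^2r^{N-1}dr.
\]
As $bw$ is decreasing, the interval $(0,s)$ contributes to the left side at least the right side of \eqref{hardy2}. This proves \eqref{hardy2}. Since $b'<0$, \eqref{Q} now gives $\mathcal Q_s\ge0$, and we let $s\to0$.
\end{proof}

\subsection{Approximation by smooth solutions}

\begin{lem}\label{approx}
Under the hypotheses of Lemma \ref{hardy}, for each $s\in(0,1/2)$ there are $f_s\in C^\infty(\R)$ and a radial solution $u_s\in C^\infty(\overline B_1)$ of $-\dv(\nabla G(\nabla u_s))=f_s(u_s)$ with the following properties. It satisfies \eqref{stab} for all $\varphi\in C^1_c(B_1)$, it equals $u$ in $B_1\setminus B_s$, and $\|\nabla u_s\|_{L^p(B_1)}$ is bounded independently of $s$. If $f>0$, then $f_s$ can be taken positive.
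\end{lem}

\begin{proof}
Fix $s$. For small $\delta>0$ let $s':=s-\delta$, and let $0\le\psi\le1$ be smooth, with $\psi=0$ on $[0,s']$ and $\psi=1$ on $[s,1]$. Put
\[
\hat f(r):=\psi(r)f(u(r))+(1-\psi(r))c_\delta,\qquad\hat b(r):=r^{1-N}\int_0^r\hat f(t)t^{N-1}dt,
\]
where the constant $c_\delta$ is determined by $\hat b(s)=b(s)$. Then $\hat b=b$ on $[s,1]$ and $\hat b=c_\delta r/N$ on $[0,s']$. As $\delta\to0$, we have $c_\delta\to Nb(s)/s>0$ and $\max_{[s',s]}|\hat b-b(s)|\to0$. Hence $0<\hat b\le2b(s)$ on $(0,s]$ for small $\delta$.

Let $\hat w:=(B')^{-1}(\hat b)$, and define $u_s$ and $f_s$ by \eqref{rad} with $\hat w$ in place of $w$. Near $r=0$ the function $\hat w$ extends to a smooth odd function, so $u_s$ is smooth. Moreover $f_s(u_s(r))=\hat f(r)$ is constant for $r\le s'$. Thus $f_s$ extends smoothly to $\R$, and can be taken positive if $f>0$. Since $\hat w\le Cw(s)\le Cs^{-\gamma}$ in $B_s$, the bound on $\nabla u_s$ holds.

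We check stability. On $(0,s')$ we have $f_s'(u_s)=0$, so it suffices to show that $\mathcal Q_{s'}(\varphi)\ge0$ for $u_s$. Write $\varphi=\hat w\eta$ and $e:=\int_{s'}^sB''(\hat w)\hat w^2\eta'^2r^{N-1}dr$. For $r\in[s',s]$ we have $|\eta(r)-\eta(s)|^2\le C_s\delta e$, with $C_s$ independent of $\delta$. Therefore
\[
\eta(r)^2\le(1+o(1))\,\eta(s)^2+o(1)\,e\qquad\text{as }\delta\to0,
\]
uniformly in $\varphi$. We apply \eqref{Q} to $u_s$ at the point $s'$, where $\hat b'=\hat b/s'$, and use \eqref{hardy2} on $[s,1]$. This gives
\[
\mathcal Q_{s'}(\varphi)\ge\Big(\frac{N-1}{N-2}-1-o(1)\Big)s^{N-2}b(s)w(s)\eta(s)^2+(1-o(1))\,e,
\]
which is nonnegative for small $\delta$.
\end{proof}

\subsection{Slopes close to a step function}
Choose smooth positive functions $g_k$ on $(0,\infty)$ with $g_k(t/2)=g_k(t)$ and $\int_{1/2}^1g_k(t)\,dt/t=\gamma\log2$, such that $g_k\to0$ in $L^1(1/2,r)$ for each $r<1$. Put
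\[
w_k(r):=\exp\Big(-\int_{1/2}^rg_k(t)\frac{dt}t\Big).
\]
Then $w_k$ has the properties required of $w$ in an admissible pair. Moreover $w_k(1)=2^{-\gamma}$, while $w_k\to1$ pointwise on $[1/2,1)$.

\begin{lem}\label{step}
Let $(b_k,w_k)$ be admissible, with $b_k\to b$ in $C^1([1/2,1])$. Suppose that $b'<0$ on $[1/2,1]$ and
\begin{equation}\label{star}
(N-1)(2^\gamma-1)\int_{1/2}^1b\,r^{N-3}dr<|b'(1)|\,(1-2^{-d/2})^2.
\end{equation}
Then $(b_k,w_k)$ satisfies \eqref{crit} for all large $k$.
\end{lem}

\begin{proof}
On $[1/2,1]$, the measures $|w_k'|w_k^{-2}dr$ have mass $2^\gamma-1$ and concentrate at $r=1$. Hence $\mathsf r\to(2^\gamma-1)/|b'(1)|$, while $\mathsf m\to(N-1)\int_{1/2}^1b\,r^{N-3}dr$.
\end{proof}

\section{Proofs of Theorems \ref{T2} and \ref{T3}}

In the first two proofs we take $b_k=b$ for all $k$, where
\begin{equation}\label{bg}
b(r)=\exp\Big(\int_r^1g(t)\frac{dt}t\Big),
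\end{equation}
and $g$ is smooth and positive, with $g(t/2)=g(t)$ and $\int_{1/2}^1g(t)\,dt/t=(p-1)\gamma\log2$. Then $(b,w_k)$ is admissible and $|b'(1)|=g(1)$.

\begin{proof}[Proof of Theorem \ref{T2}]
Let $\gamma:=1+N/q$. The inequality $q>q_*$ is equivalent to $d>0$. In \eqref{bg} we have $b\le2^{(p-1)\gamma}$ on $[1/2,1]$ for every choice of $g$, whereas $g(1)$ can be as large as we wish. We can therefore arrange \eqref{star}. Fix $k$ as in Lemma \ref{step}, and let $G$ and $u$ be associated with $(b,w_k)$. Near the origin $u\ge cr^{-N/q}$, so $u\notin L^q(B_{1/2})$. The solutions of Lemma \ref{approx}, with $s\to0$, have all the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3} {\rm(i)}]
Let $N=6$, $p=2$ and $\gamma=1$, so that $d=2$. With $b$ as in \eqref{bg}, we have $f(u(r))=(5-g(r))\,b(r)/r$, and \eqref{star} reads
\begin{equation}\label{six}
\int_{1/2}^1b\,r^3dr<\frac{g(1)}{20}.
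\end{equation}
Let $r_0:=2^{-4/5}$, so that $5\log(2r_0)=\log2$. We can choose $0<g<5$ with $g(1)$ arbitrarily close to $5$, and with $g$ arbitrarily close to $5\cdot\mathbf 1_{[1/2,r_0]}$ in $L^1(1/2,1)$. Then $b$ is uniformly close to $\max\{1,(r_0/r)^5\}$ on $[1/2,1]$. For this last function, the integral in \eqref{six} equals
\[
\frac{1-r_0^4}4+r_0^5\Big(2-\frac1{r_0}\Big)=\frac14-2r_0^4\Big(\frac58-r_0\Big).
\]
This is less than $1/4$, because $r_0^5=1/16<(5/8)^5$. Hence \eqref{six} holds for a suitable $g$ with $0<g<5$. Then $f>0$ and $u$ is unbounded, and we conclude by Lemmas \ref{step} and \ref{approx}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3} {\rm(ii)}]
Let $N=9$, $p=2$ and $\gamma=1$, so that $d=5$. This time we prescribe the right-hand side, and put
\[
h_k(r):=\int_r^\infty w_k^3\,dt,\qquad b_k(r):=r^{-8}\int_0^rh_k(t)\,t^8dt.
\]
Then $h_k(r/2)=4h_k(r)$ and $b_k(r/2)=2b_k(r)$. Formula \eqref{rad} for $(b_k,w_k)$ gives $f(u(r))=h_k(r)>0$, and hence
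\[
f'(u(r))=w_k(r)^2.
\]
The function $u$ maps $(0,\infty)$ onto $\R$, and both $u$ and $w_k$ are decreasing. So $f$ is smooth, positive, increasing and convex on $\R$, with $f'(t)\to\infty$ as $t\to\infty$. By Lemmas \ref{hardy} and \ref{step}, it remains to show that $b_k$ converges in $C^1([1/2,1])$ to a function $b$ with $b'<0$ that satisfies \eqref{star}. This also makes $(b_k,w_k)$ admissible for large $k$.

For $j\ge0$ we have $w_k\to2^{-j}$ on $[2^{j-1},2^j)$. Thus, uniformly on $[1/2,1]$,
\[
h_k(r)\to1-r+\sum_{j\ge1}2^{j-1}8^{-j}=\frac76-r.
\]
By scaling, $b_k$ converges uniformly on $[1/2,1]$, and so does $b_k'=h_k-8b_k/r$. The limit solves $b'+8b/r=\frac76-r$ with $b(1/2)=2b(1)$. Therefore
\[
b(r)=\frac{7r}{54}-\frac{r^2}{10}+\frac c{r^8},\qquad c:=\frac7{360\cdot254}.
\]
The function $r/5+8cr^{-9}$ attains its minimum at $r_1:=(7/254)^{1/10}$, where it equals $2r_1/9$. Since $r_1>7/12$,
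\[
b'(r)=\frac7{54}-\frac r5-\frac{8c}{r^9}\le\frac7{54}-\frac{2r_1}9<0.
\]
Finally,
\[
8\int_{1/2}^1b\,r^6dr=8\Big(\frac7{432}\cdot\frac{255}{256}-\frac1{90}\cdot\frac{511}{512}+c\Big)<0.042,
\]
whereas
\[
|b'(1)|\,(1-2^{-5/2})^2>\frac{19}{270}\cdot0.67>0.047.
\]
This proves \eqref{star}.
\end{proof}

\section{Proof of Theorem \ref{T4}}

As in Section \ref{S3}, we may assume that $u$ is stable in $\Omega_0$ with bounded gradient. Now $\omega=w^2$ and $K=1$. The sign of $f$ enters only through the following estimate, which is essentially contained in \cite[Section 2]{CFRS}.

\begin{lem}\label{cacc}
If $f\ge0$ and $Q$ is a dyadic cube of side $\ell$, then
\[
\int_Q|\nabla(w^2)|\le\frac{C(N)}\ell\int_{2Q}w^2.
\]
\end{lem}

\begin{proof}
Outside $Z_u$ we have $\Pi\nabla w=w\tau$ and $\partial_\nu w=-f(u)-w\tr R$. Hence
\[
|\nabla(w^2)|\le Cw^2|R|+2wf(u),\qquad2wf(u)=-\dv(w\nabla u)-w^2\tr R.
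\]
The function $w^2$ and the field $w\nabla u$ are of class $C^1$, and their derivatives vanish on $Z_u$. For $\eta\in C^1_c(2Q)$ it follows that
\[
\int|\nabla(w^2)|\,\eta^2\le C\int w^2\big(|R|\eta^2+|\eta||\nabla\eta|\big).
\]
Take $0\le\eta\le1$ with $\eta=1$ in $Q$ and $|\nabla\eta|\le C/\ell$, and use the Cauchy--Schwarz inequality and \eqref{P}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Let $a=2+2\sqrt{N-1}$. Since $N\ge26$, we have $N\ge2a+2$, so we can fix $M$ with
\[
a<N+1-\frac Na<M<N-1.
\]
We are in situation (b). Apply Theorem \ref{cubes} with $D=M-1$, and then Lemma \ref{cacc} on each cube of the covering. For every $(n,\ell)$-set $S$ we obtain
\[
\int_S|\nabla(w^2)|\le C\sum_i\frac1{\ell_i}\int_{2Q_i}w^2\le C\,n^{\frac{a-1}{M-1}}\,\ell^{a-1}\int_{\Omega_0}w^2.
\]
By the choice of $M$, we have $(a-1)/(M-1)<a/N<1$. Lemma \ref{emb}, with $\alpha=a-1$, gives
\[
\|w^2\|_{L^{N/(N-a),\infty}(Q_0)}\le C\int_{\Omega_0}w^2.
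\]
Since $s_N=2N/(N-a)$, the theorem follows.
\end{proof}

\end{document}
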